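\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Qb{\overline{\mathbb{Q}}}
\def\sM{\mathcal{M}}
\def\sD{\mathcal{D}}
\def\sE{\mathcal{E}}
\def\sK{\mathcal{K}}
\def\Rat{\mathrm{Rat}}
\def\Per{\mathrm{Per}}
\def\Fix{\mathrm{Fix}}
\def\Lip{\mathrm{Lip}}
\def\pr{\mathrm{pr}}
\def\ord{\mathrm{ord}}
\def\hh{\hat{h}}
\def\la{\lambda}

\begin{document}

\title{Rigidity of the multiplier spectrum at a single period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that one period of the multiplier spectrum determines a rational map up to intertwining. More precisely, for every $d\geq2$ there is an integer $N(d)$ such that any two non-exceptional rational maps of degree $d$ with the same multipliers at some period $n\geq N(d)$ are intertwined. No pair has to be excluded. The same holds for lengths, up to complex conjugation, and it suffices that the maps share $d^{2n/3}$ of their $d^n+1$ multipliers or lengths. We also answer a question of Xie by showing that the locus of stably isospectral pairs is Zariski closed.
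\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we ask what the multipliers at one period say about a rational map $f:\P^1(\C)\to\P^1(\C)$. We look for an answer that holds at every point of the moduli space, with bounds depending only on the degree.

\subsection{The multiplier and length spectra}
Fix $d\geq2$. Let $\Rat_d$ be the space of rational maps of degree $d$ and $\sM_d$ its quotient by conjugacy. We write $f^n$ for the $n$-th iterate of $f$. Let $S_n(f)$ be the multiset of the multipliers $(f^n)'(x)$ at the $d^n+1$ fixed points of $f^n$, counted with multiplicity, and let $L_n(f)$ be the multiset of their absolute values. The sequences $(S_n(f))_n$ and $(L_n(f))_n$ are the \emph{multiplier spectrum} and the \emph{length spectrum}. Maps with equal multiplier spectra are \emph{isospectral}. We denote by $\Fix^*(f^n)$ the set of fixed points of $f^n$ with non-zero multiplier, and by $\overline f$ the complex conjugate of $f$.

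A map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d$ is the Chebyshev polynomial. We use three standard facts about such maps \cite{Mil}. They form a Zariski closed subset of $\Rat_d$ defined over $\Q$. They have only finitely many multiplier spectra. Finally, for exceptional $f$, all but at most four elements of $L_n(f)$ equal $d^{n/2}$ in the Latt\`es case, and $d^n$ otherwise.

The \emph{degree} of a curve in $\P^1\times\P^1$ is the larger entry of its bidegree. We call a curve \emph{transverse} if it is irreducible and dominates both factors. Two maps $f,g$ are \emph{intertwined} if $(f,g)$ has a periodic transverse curve.

The starting point of the subject is the following theorem \cite{McM}.

\begin{Thm}[McMullen]
Outside the flexible Latt\`es locus, only finitely many points of $\sM_d(\C)$ have a given multiplier spectrum.
\end{Thm}

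Gauthier, Okuyama and Vigny \cite{GOV} obtained finiteness from a single large period, and Ji and Xie \cite{JX1} obtained it from the length spectrum. Ji and Xie \cite{JX2} then proved that a general map is determined by its multiplier spectrum. For a general map, the periods one and two suffice, by Huguin \cite{Hug2} for polynomials and by Zhang \cite{Zh2} for rational maps.

Much less is known about special maps. Following a question of Pakovich \cite{PakRec}, Ji and Xie \cite{JX2} conjectured that isospectral non-Latt\`es maps are \emph{equivalent}, that is, joined by a chain of \emph{elementary transformations} $U\circ V\mapsto V\circ U$. Equivalent maps are intertwined. In this direction, Zhang proved the following \cite[Theorem~1.9]{Zh1}.

\begin{Thm}[Zhang]\label{zhang}
Consider an irreducible curve over $\Qb$ of pairs of conjugacy classes of degree $d$ polynomials, along which both classes vary. If all but finitely many of the pairs are isospectral and non-conjugate, then all of them are intertwined.
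\end{Thm}

The proof uses the variation of the parameter, so it does not apply to isolated pairs.

\subsection{Statement of the main results}

\subsubsection*{A single period}
The common elements of two multisets are counted with the smaller of their two multiplicities.

\begin{Thm}\label{main}
Let $d\geq2$ and $1/2<\theta<1$. There exists $N=N(d,\theta)$ such that the following hold for all $n\geq N$ and all $f,g\in\Rat_d(\C)$ with $f$ non-exceptional.
\begin{enumerate}[(1)]
\item If $S_n(f)$ and $S_n(g)$ have at least $d^{\theta n}$ common elements, then $g$ is non-exceptional and $f$ is intertwined with $g$.
\item If $L_n(f)$ and $L_n(g)$ have at least $d^{\theta n}$ common elements, then $g$ is non-exceptional and $f$ is intertwined with $g$ or with $\overline g$.
\end{enumerate}
\end{Thm}

Thus Theorem~\ref{zhang} extends to rational maps and to isolated pairs, including postcritically finite ones, and one period can replace the whole spectrum. Agreement along an arithmetic progression, the subject of \cite[Question~5.1]{Zh1}, also forces intertwining.

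\begin{Rem}
In Theorem~\ref{main}, ``intertwined'' cannot be improved to ``equivalent''. The polynomials $z^2(z^3+1)$ and $z^2(z+1)^3$ have the same $S_n$ for every odd $n$, but they are not isospectral \cite[Example~4.9]{Zh1}. We do not decide here whether isospectral maps are equivalent. Our proof does not give an explicit value of $N$.
\end{Rem}

Intertwining reduces to conjugacy on a dense Zariski open set of rational maps \cite{PakGen}, and likewise for polynomials \cite[Theorem~1.5 and Proposition~1.7]{Zh1}. This gives the following corollary, in which the open set does not depend on the period.

\begin{Cor}
For every $d\geq2$ there are an integer $N$ and a non-empty Zariski open set $U\subset\Rat_d(\C)$ with the following property. Let $f,g\in U$ and $n\geq N$. If $S_n(f)=S_n(g)$, then $f$ is conjugate to $g$. If $L_n(f)=L_n(g)$, then $f$ is conjugate to $g$ or $\overline g$. The same holds in the space of polynomials of degree $d$.
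\end{Cor}

\subsubsection*{The stable multiplier spectrum}
Two maps $f,g\in\Rat_d(\C)$ are \emph{stably isospectral} if $f^k$ and $g^k$ are isospectral for some $k\geq1$. Such pairs form a countable union of closed subvarieties of $\sM_d\times\sM_d$. Xie asked whether this union is closed \cite[Question~5.5]{Zh1}.

\begin{Thm}\label{stable}
For every $d\geq2$ there exists $M\geq1$ such that $f^M$ and $g^M$ are isospectral whenever $f,g\in\Rat_d(\C)$ are stably isospectral. In particular, the stably isospectral locus is Zariski closed in $\sM_d(\C)\times\sM_d(\C)$.
\end{Thm}

\subsubsection*{Relations among multipliers}
Both theorems come from a statement about multiplicative relations.

\begin{Thm}\label{rel}
Let $d\geq2$, $r,B\geq1$ and $1/2<\theta'<\theta<1$. There exist $N$ and $D_0$, depending only on these numbers, with the following property. Let $n\geq N$, let $f_1,\dots,f_r\in\Rat_d(\C)$ be non-exceptional, and let $e_0,\dots,e_r$ be integers in $[-B,B]$ with $e_1\cdots e_r\neq0$. Let $E\subset\prod_{i=1}^r\Fix^*(f_i^n)$ be a set on which every coordinate projection is injective, with $\#E\geq d^{\theta n}$. For $x\in E$ put $\la_i(x)=(f_i^n)'(x_i)$, and assume that
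\begin{equation}\label{relation}
d^{e_0n}\la_1(x)^{e_1}\cdots\la_r(x)^{e_r}\quad\text{is a root of unity for every }x\in E.
\end{equation}
Then there are indices $i\neq i'$, an integer $0\leq j<n$, an $(f_i,f_{i'})$-periodic transverse curve $Y$ of degree at most $D_0$, and at least $d^{\theta'n}$ elements $x\in E$ for which $(x_i,f_{i'}^j(x_{i'}))\in Y$ and $\la_i(x)/\la_{i'}(x)$ is a root of unity. In particular, $r\geq2$.
\end{Thm}

The proof is by contradiction and takes place over $\Qb$. Suppose that no curve of bounded degree contains many of the points $(x_i,f_{i'}^j(x_{i'}))$. There are then two steps.

In the first step we bound the heights of the maps. If $x_i$ is very close to a critical point at some place, then \eqref{relation} forces another of the cycles to approach a critical point at that place. An auxiliary polynomial shows that such simultaneous approximations are rare. Hence the critical heights are small compared with the heights of the maps, and Ingram's theorem \cite{Ing} bounds the latter.

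In the second step we work at the archimedean places, where the maps now range over a compact set. We view $\log|\la_i|$ as a Birkhoff sum and correlate \eqref{relation} with a function of $x_1$. By Zdunik's theorem \cite{Zdu}, the first sum contributes a definite amount. By equidistribution, the others contribute almost nothing.

In both steps one must add up $n$ error terms, one for each $j$. Lemma~\ref{strata} sorts the points by the degree of the curves on which they accumulate, and turns this sum into a convergent series. This is why $D_0$ does not depend on $n$. The uniform Manin--Mumford theorem of Ji and Yap \cite{JY} can then be applied.

Several ideas are borrowed. Huguin \cite{Hug1} and Ji, Xie and Zhang \cite{JXZ} applied arithmetic equidistribution to multipliers. The link between small multipliers and critical orbits is used in \cite{BIJL,Ing}. Treating large and bounded heights separately follows \cite{DKY,JY}.

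\subsection{Organization of the article}
In \S~\ref{S2}, we collect results on periodic curves. In \S~\ref{S3}, we prove adelic estimates whose dependence on the maps is controlled by their heights. Theorems~\ref{rel} and~\ref{main} are proved in \S~\ref{S4}, and Theorem~\ref{stable} in \S~\ref{S5}. Some questions are raised in \S~\ref{S6}.

\section{Periodic curves and generalized Latt\`es maps}\label{S2}
We need two recent uniformity results. Part (1) below is \cite[Theorem~1.2]{JY}. Part (2) follows from \cite[Theorem~1.2]{DM}; see also \cite[\S~1]{PakPer}.

\begin{Thm}[Ji and Yap; DeMarco and Mavraki]\label{unif}
For all $d\geq2$ and $D\geq1$ there exists $C(d,D)$ with the following property. Let $f,g\in\Rat_d(\C)$ be non-exceptional and let $Y$ be a transverse curve of degree at most $D$.
\begin{enumerate}[(1)]
\item If $Y$ contains more than $C(d,D)$ preperiodic points of $(f,g)$, then $Y$ is preperiodic.
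\item If $Y$ is periodic, then its period is at most $C(d,D)$.
\end{enumerate}
\end{Thm}

\begin{Lem}\label{branch}
Let $Y$ be an $(f,g)$-preperiodic transverse curve of degree at most $D$. If $Y$ meets $\Fix^*(f^n)\times\Fix^*(g^n)$, then $Y$ is periodic. For all but at most $4D^2$ points $(x,y)$ of this intersection, $(f^n)'(x)/(g^n)'(y)$ is a root of unity.
\end{Lem}
\begin{proof}
At such a point, $(f,g)^n$ is a local automorphism. It therefore permutes the finitely many branches through this point of the curve $\bigcup_{k\geq0}(f,g)^k(Y)$. So some $(f,g)^{nq}$ preserves a branch of $Y$, and $Y$ is periodic. If both projections are unramified on this branch, then its tangent line is an eigenline distinct from the two axes. In that case $(f^n)'(x)^q=(g^n)'(y)^q$. By the Riemann--Hurwitz formula, each projection has at most $2D^2$ ramification points on the normalization of $Y$.
\end{proof}

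The rest of this section is used only in \S~\ref{S5}. A map $A$ is a \emph{generalized Latt\`es map} if there is a good orbifold on $\P^1$, with ramification function $\nu\not\equiv1$, such that $\nu(A(z))=\nu(z)\gcd(\deg_zA,\nu(A(z)))$ for all $z$. Exceptional maps are of this kind. Whether a map is of this kind is unchanged by iteration and by elementary transformations \cite[\S\S~2--3]{PakInv}.

\begin{Thm}[Pakovich]\label{pak}
\leavevmode
\begin{enumerate}[(1)]
\item For every non-exceptional $f$, there are a map $A$ which is not generalized Latt\`es and a Galois covering $\pi:\P^1\to\P^1$ with $\pi\circ A=f\circ\pi$.
\item Suppose that $A_1,A_2$ are not generalized Latt\`es. Let $Y$ be an $(A_1,A_2)$-invariant transverse curve, and let $R$ be the induced map on its normalization $\tilde Y$. Then there are $s\geq0$ and morphisms $w_i:\P^1\to\tilde Y$ with $w_i\circ\pr_i=R^s$ for $i=1,2$.
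\end{enumerate}
\end{Thm}

For (1), see \cite[Theorem~4.14]{PakInv} and \cite[\S~2.1]{PakPer}. For (2), \cite[Theorem~1.1]{PakInv} gives a parametrization $(X_1,X_2)$ of $Y$ and maps $R_0,W_1,W_2$ with $A_i\circ X_i=X_i\circ R_0$ and $W_i\circ X_i=R_0^s$. One obtains $w_i$ by composing $W_i$ with the lift $\P^1\to\tilde Y$ of the parametrization.

\begin{Lem}\label{lift}
In Theorem~\ref{pak} (1), choose $\pi$ of minimal degree and let $\Gamma$ be its Galois group. Then there is an automorphism $\iota$ of $\Gamma$ with $A\circ\gamma=\iota(\gamma)\circ A$ for all $\gamma\in\Gamma$. Moreover, $\#\Gamma\leq\max(60,2d)$, where $d=\deg f$.
\end{Lem}
\begin{proof}
Since $\pi\circ A\circ\gamma=\pi\circ A$, the formula defines an endomorphism $\iota$. Let $\pi_0$ be the quotient by its kernel. Then $A=A_1\circ\pi_0$ and $\pi=\pi_1\circ\pi_0$, and the pair $(\pi_0\circ A_1,\pi_1)$ has the same properties as $(A,\pi)$. By minimality the kernel is trivial.

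If $\#\Gamma>60$, then $\Gamma$ has a characteristic cyclic subgroup of index at most $2$. In a suitable coordinate it is generated by $z\mapsto\zeta z$, where $\zeta$ has order $m$. The zeros and poles of $A$ in $\C^\times$ then fall into orbits of size $m$. There is at least one of them because $A$ is not a power map. Hence $m\leq d$.
\end{proof}

\section{Adelic estimates}\label{S3}
In this section, $f_1,\dots,f_r\in\Rat_d(\Qb)$ are maps for which $\infty$ is not a critical point. Put $H=1+\sum_ih(f_i)$, where $h(f_i)$ is the Weil height of the coefficients. The letter $C$ denotes constants depending only on $d$ and $r$, which may change from line to line.

\subsection{Local notation}
We work over a number field containing all the algebraic numbers under discussion, and enlarge it when needed. Each $|\cdot|_v$ extends a standard absolute value of $\Q$. \emph{Every sum over places carries the usual normalized weights.} Thus the product formula reads $\sum_v\log|a|_v=0$, and the archimedean places have total weight $1$.

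Let $\|\cdot\|_v$ be the Euclidean norm if $v$ is archimedean and the maximum norm otherwise. The chordal distance is $[x,y]_v=|\tilde x\wedge\tilde y|_v/(\|\tilde x\|_v\|\tilde y\|_v)\leq1$, where tildes denote homogeneous coordinates. Choose homogeneous lifts $F_i$ of $f_i$ with resultant $1$, and let $J_i=d^{-1}\det DF_i$. Set
$$\ell_v=C_0\Big(\epsilon_v+\big|\log|d|_v\big|+\sum_i\Big(\log^+\|F_i\|_v+\big|\log\|J_i\|_v\big|+\sum_c\log^+|c|_v\Big)\Big).$$
Here $\epsilon_v$ is $1$ at archimedean places and $0$ elsewhere, $c$ runs over the critical points of $f_i$ with multiplicity, and $C_0=C_0(d)$ is large. Elementary height estimates give $\sum_v\ell_v\leq CH$.

Let $f$ be one of the $f_i$, with lift $F$ and Jacobian form $J$. We often omit the index $v$. Put $u_0(x)=\log\|F(\tilde x)\|-d\log\|\tilde x\|$. Let $\phi=\log\|f'\|$, where $\|f'(x)\|=|J(\tilde x)|\,\|\tilde x\|^2/\|F(\tilde x)\|^2$ is the chordal derivative. For large $C_0$, the resultant identities and the factorization of $J$ give the following.
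\begin{itemize}
\item We have $|u_0|\leq\ell_v$, and $f$ is $e^{\ell_v}$-Lipschitz.
\item If $v$ is archimedean, then $u_0$ is $e^{\ell_v}$-Lipschitz. Otherwise it is constant on balls of radius $e^{-\ell_v}$.
\item With the sum taken over the critical points of $f$,
\begin{equation}\label{deriv}
\Big|\phi(x)-\sum_c\log[x,c]\Big|\leq\ell_v.
\end{equation}
\end{itemize}
Let $u=\sum_{j\geq0}d^{-j-1}u_0\circ f^j$, so that $|u|\leq\ell_v$. For $k\geq1$ put
$$\rho_k=e^{-3k\ell_v},\qquad p_k(x,y)=\log^+\frac{\rho_k}{[x,y]}.$$
The proximity function $p_k$ decreases with $k$. Splitting the series for $u$ at $j=k$ gives
\begin{equation}\label{holder}
[x,y]\leq\rho_k\quad\Longrightarrow\quad|u(x)-u(y)|\leq Cd^{-k}\ell_v.
\end{equation}

For a binary form $P$ of degree $m$, set $\|P(x)\|=|P(\tilde x)|\,\|\tilde x\|^{-m}e^{-mu(x)}$. We use the same notation for forms in several points, each point carrying the function $u$ of its own map. If $P(x)\neq0$, then $\sum_v\log\|P(x)\|_v=-m\hh_f(x)$, where $\hh_f$ is the canonical height. The Green function
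$$G(x,y)=-\log[x,y]+u(x)+u(y)$$
satisfies $\sum_vG_v(x,y)=\hh_f(x)+\hh_f(y)$ for $x\neq y$. In particular, if $x$ is preperiodic and $c\neq x$ is critical, then
\begin{equation}\label{liouville}
\sum_vp_{k,v}(x,c)\leq CH.
\end{equation}

Let $\mu=\mu_{f,v}$ be the equilibrium measure on the Berkovich line. Since the resultant is $1$, we have $\int G(x,y)\,d\mu(y)=0$. The pairing $\langle\nu,\nu'\rangle=\iint G\,d\nu\,d\nu'$ is positive semidefinite on measures with continuous potentials. For a probability measure $\nu$, the number $\langle\nu,\nu\rangle$ is the energy of $\nu-\mu$. See \cite[Chapter~10]{BR} and \cite{FRL}.

\subsection{Points on the line}
The next lemma is the energy method of Favre and Rivera-Letelier \cite{FRL}, with the constants tracked. For a list of points $x_1,\dots,x_m$, let $\alpha$ be the proportion of the $m^2$ pairs $(s,t)$ with $x_s=x_t$. Put
$$\Delta_v=\frac1{m^2}\sum_{x_s\neq x_t}G_v(x_s,x_t).$$

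\begin{Lem}\label{energy}
Let $k\geq1$ and $\sE_v=\Delta_v+C_1\ell_v(d^{-k}+k\alpha)$, where $C_1=C_1(d)$ is large.
\begin{enumerate}[(1)]
\item At every place, $\sE_v\geq0$.
\item If $v$ is archimedean and $\psi$ is Lipschitz, then
$$\Big|\frac1m\sum_s\psi(x_s)-\int\psi\,d\mu\Big|\leq C\|\nabla\psi\|_2\,\sE_v^{1/2}+\rho_k\Lip(\psi),$$
where $\|\nabla\psi\|_2$ is the Dirichlet norm.
\item If the $x_s$ are distinct preperiodic points and $c\in\P^1(\Qb)$ is not preperiodic, then
$$\frac1m\sum_s\sum_vp_{k,v}(x_s,c)\geq\hh_f(c)-CHk\,(d^{-k}+1/m)^{1/2}.$$
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\nu_x$ be the uniform measure on the circle of chordal radius $\rho=\rho_{k+1}$ about $x$. At a finite place, this means the Dirac mass at the corresponding Berkovich point. We have $\int\log[z,y]\,d\nu_x(z)=\log\max([x,y],\rho)$, up to an error $O(\rho^2)$ at archimedean places. Integrating again and using \eqref{holder}, we get
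$$G(x,y)-p_k(x,y)-Cd^{-k}\ell_v\leq\langle\nu_x,\nu_y\rangle\leq\min\big(G(x,y),Ck\ell_v\big)+Cd^{-k}\ell_v,$$
where $x\neq y$ in the first inequality. For that inequality at an archimedean place, distinguish the cases $[x,y]\geq2\rho$ and $[x,y]<2\rho$, and use $3\rho\leq\rho_k$.

Thus $\nu=\frac1m\sum_s\nu_{x_s}$ satisfies $0\leq\langle\nu,\nu\rangle\leq\sE_v$, which proves (1). Part (2) follows from the inequality $|\int\psi\,d(\nu-\mu)|\leq C\|\nabla\psi\|_2\langle\nu,\nu\rangle^{1/2}$.

In (3) we have $\sum_v\Delta_v=0$ and $\alpha=1/m$. The Cauchy--Schwarz inequality gives
$$\sum_v\langle\nu,\nu_c\rangle_v\leq\big(CH(d^{-k}+k/m)\big)^{1/2}(CHk)^{1/2}.$$
Now sum the lower bound for $\langle\nu_{x_s},\nu_c\rangle$ over $s$ and $v$.
\end{proof}

We use the basis of products of iterates from \cite{Bak}. Let $D=d^k$, and let $P_1,\dots,P_D$ be the forms $\prod_{j=0}^{k-1}m_j\circ F^j$, where each $m_j$ is a monomial of degree $d-1$. They have degree $D-1$.

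\begin{Lem}\label{basis}
The forms $P_I$ are linearly independent and satisfy $\|P_I\|_v\leq e^{dk\ell_v}$. For distinct points $x_1,\dots,x_D$,
$$\log\big\|\det(P_I(x_s))\big\|_v=-\tfrac12D^2\Delta_v.$$
\end{Lem}
\begin{proof}
The function $\log\|\tilde x\|+u(x)$ is multiplied by $d$ under $F$. This gives the bound on $\|P_I\|$. Independence follows by induction, because $1,z,\dots,z^{d-1}$ is a basis of $\C(z)$ over $\C(f)$.

The determinant of the $P_I$ in the monomial basis is therefore a polynomial in the coefficients of $F$ that vanishes only where the resultant does. As the resultant is irreducible, the determinant is a constant times a power of it. Taking $F=(X^d,Y^d)$ shows that the constant is $\pm1$. The last assertion is now the Vandermonde formula.
\end{proof}

\subsection{Points on the product}
Let $g$ be another of the maps $f_i$, and let $Q_1,\dots,Q_D$ be the corresponding forms. The first lemma bounds a generalized greatest common divisor by means of a form with high vanishing at one point, as in \cite{GP}.

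We use the absolute Siegel lemma \cite[Lemme~4.7]{DP}. It says that a subspace $W\subset\Qb^{\,l}$ of dimension $m\geq1$ contains a non-zero vector of height at most $h(W)/m+\frac12\log m+1$. Here $h(W)$ is at most the sum of the Euclidean heights of any linear forms defining $W$.

\begin{Lem}\label{gcd}
Let $c$ and $c'$ be critical points of $f$ and $g$, and let $k\geq1$. There is a curve of degree less than $d^k$ such that every $(f,g)$-preperiodic point $(x,y)$ outside it satisfies
$$\sum_v\min\big(p_{k+1,v}(x,c),\,p_{k+1,v}(y,c')\big)\leq CHkd^{-k/2}.$$
\end{Lem}
\begin{proof}
Let $T=\lfloor\sqrt D\rfloor$. We look for a form $\Theta=\sum\xi_{IJ}P_I(x)Q_J(y)$ vanishing to order at least $T$ at $(c,c')$. This imposes at most $D$ linear conditions on $D^2$ unknowns. By Cauchy's inequality on the unit bidisc about $(c,c')$, their coefficients are bounded by $e^{CD\ell_v}$. So each condition has height at most $CDH$. Siegel's lemma gives a solution $\xi\neq0$ with $h(\xi)\leq CkH$. By Lemma~\ref{basis}, $\Theta\neq0$ and $\|\Theta\|_v\leq\|\xi\|_ve^{Ck\ell_v}$ everywhere.

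Let $m_v$ be the minimum in the statement. If $m_v>0$, then $|x-c|\leq e^{\ell_v}[x,c]\leq\rho_ke^{-m_v}$, and likewise for $|y-c'|$. On the bidisc of radius $\rho_k$ about $(c,c')$, the ratio of $\|\Theta\|$ to the absolute value of the dehomogenized polynomial varies by a factor at most $e^{C\ell_v}$, by \eqref{holder}. The Schwarz lemma therefore gives
$$\log\|\Theta(x,y)\|_v\leq\log\|\xi\|_v+Ck\ell_v-Tm_v.$$
This also holds when $m_v=0$. If $\Theta(x,y)\neq0$, then the left-hand side has sum zero over all places. Hence $T\sum_vm_v\leq CkH$.
\end{proof}

The second lemma says that a configuration with a large determinant has nearly independent coordinates. It is a quantitative form of the principle behind \cite{BBW}. For related results on a fixed dynamical system, see \cite{Yap}.

\begin{Lem}\label{indep}
Let $v$ be archimedean with $\ell_v\leq\ell$, let $D=d^k$, and let $\tau\geq1$. Let $(x_s,y_s)$, $1\leq s\leq D^2$, be points such that
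$$\sD=\det\big(P_I(x_s)Q_J(y_s)\big)_{s,(I,J)}$$
satisfies $\log\|\sD\|_v\geq-D^2k\tau$. Let $a,b$ be real $1$-Lipschitz functions with $\int a\,d\mu_f=0$ and $|b|\leq1$. Then
$$\Big|\frac1{D^2}\sum_sa(x_s)b(y_s)\Big|\leq C(d,\ell)\,k\tau D^{-1/2}.$$
\end{Lem}
\begin{proof}
In this proof, $C$ may depend on $\ell$. Put $T=\sqrt D$ and $\bar b=\int b\,d\mu_g$. Let $\omega$ be the spherical probability measure. On forms $Q$ of degree $D-1$, consider the Hermitian forms
$$N_0(Q)=\int\|Q\|^2\,d\omega,\qquad N_1(Q)=\int\|Q\|^2e^{-2Tb}\,d\omega.$$
By \eqref{holder} and the mean value inequality on discs of radius $\rho_k$,
\begin{equation}\label{BM}
\|Q(y)\|^2\leq e^{Ck}N_0(Q),\qquad\|Q(y)\|^2e^{-2Tb(y)}\leq e^{Ck}N_1(Q).
\end{equation}
Choose a basis $R_1,\dots,R_D$ which is orthonormal for $N_0$ and orthogonal for $N_1$. Write $N_1(R_J)=e^{-2T\beta_J}$. Then $|\beta_J|\leq1$ and
\begin{equation}\label{local}
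\log\|R_J(y)\|\leq Ck-T(\beta_J-b(y))^+.
\end{equation}

We first show that
\begin{equation}\label{beta}
\frac1D\sum_J\beta_J\geq\bar b-\frac{Ck}T.
\end{equation}
Express the Gram determinants of the $Q_J$ as integrals over $z\in\P^1(\C)^D$. By Lemma~\ref{basis},
$$e^{-2T\sum_J\beta_J}=\frac{\int e^{-D^2\Delta(z)-2T\sum_sb(z_s)}\,d\omega^{\otimes D}}{\int e^{-D^2\Delta(z)}\,d\omega^{\otimes D}}.$$
Since $\int\Delta\,d\mu_g^{\otimes D}=0$, the integrand in the denominator is at least $1$ somewhere. Applying \eqref{BM} in each variable shows that the denominator is at least $e^{-CkD}$. By Lemma~\ref{energy}, the exponent in the numerator is at most
$$-D^2\sE+CTD\,\sE^{1/2}-2TD\bar b+CkD\leq-2TD\bar b+CkD.$$
This proves \eqref{beta}.

Next replace the $Q_J$ by the $R_J$ in $\sD$. By Hadamard's inequality, this lowers $\log\|\sD\|$ by at most $CkD^2$. Expand the new determinant along the $D$ groups of columns with fixed $J$. There are at most $D^{D^2}$ terms. Each has the form
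$$\pm\prod_J\Big(\det(P_I(x_s))_{s\in B_J}\prod_{s\in B_J}R_J(y_s)\Big),$$
where $(B_J)$ is a partition of the indices into blocks of size $D$. Take the largest term, and let $\Delta_J$ be the quantity $\Delta$ for $(x_s)_{s\in B_J}$. By Lemma~\ref{basis} and \eqref{local},
$$\frac{D^2}2\sum_J\Delta_J+T\sum_J\sum_{s\in B_J}(\beta_J-b(y_s))^+\leq CD^2k\tau.$$
Also $\Delta_J\geq-Ck/D$ by Lemma~\ref{energy} (1). Put $\varepsilon=k\tau/T$. Using Lemma~\ref{energy} (2), we deduce that
\begin{equation}\label{blocks}
\frac1D\sum_J\Big|\frac1D\sum_{s\in B_J}a(x_s)\Big|\leq C\varepsilon,\qquad\frac1{D^2}\sum_J\sum_{s\in B_J}(\beta_J-b(y_s))^+\leq C\varepsilon.
\end{equation}
The first estimate, with the two factors exchanged, gives $|D^{-2}\sum_sb(y_s)-\bar b|\leq C\varepsilon$. Combining this with \eqref{beta} and the second estimate, we obtain
$$\frac1{D^2}\sum_J\sum_{s\in B_J}|b(y_s)-\beta_J|\leq C\varepsilon.$$
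Since $|a|\leq1$, we may replace $b(y_s)$ by $\beta_J$ on each block. The first estimate in \eqref{blocks} finishes the proof.
\end{proof}

\section{Relations among multipliers}\label{S4}

\subsection{Theorems of Ingram and Zdunik}
The first statement combines \cite[Theorem~1]{Ing} with \cite[Lemma~6.32]{Sil}. The second is the main step of \cite{Zdu}.

\begin{Thm}[Ingram]\label{ingram}
Every non-Latt\`es map in $\Rat_d(\Qb)$ is conjugate to a map $f$ with $h(f)\leq C(d)\big(1+\sum_c\hh_f(c)\big)$, where $c$ runs over the critical points.
\end{Thm}

\begin{Thm}[Zdunik]\label{zdunik}
Let $f\in\Rat_d(\C)$. If $\log\|f'\|$ differs by a constant from $w\circ f-w$ for some $w\in L^2(\mu_f)$, then $f$ is exceptional.
\end{Thm}

On a compact subset of $\Rat_d(\C)$, the potentials $u$ are uniformly H\"older by \eqref{holder}. So a ball of radius $t$ has $\mu_f$-measure at most $Ct^{1/C}$. Consequently the functions $G(\cdot,y)$ are bounded in $L^2(\mu_f)$, and \eqref{deriv} gives
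\begin{equation}\label{mutail}
\mu_f\{\phi<-t\}\leq Ce^{-t/C}.
\end{equation}

\begin{Lem}\label{variance}
Let $\sK\subset\Rat_d(\C)$ be a compact set of non-exceptional maps. There are $C,\sigma>0$ such that every $f\in\sK$ admits a $1$-Lipschitz function $\psi$ with $\int\psi\,d\mu_f=0$ for which the numbers
$$c_j=\int\psi\cdot(\phi\circ f^j)\,d\mu_f,\qquad c_{-j}=\int(\psi\circ f^j)\cdot\phi\,d\mu_f\qquad(j\geq0)$$
satisfy $|c_j|\leq Cd^{-|j|}$ and $\sum_{j\in\mathbb Z}c_j\geq\sigma$.
\end{Lem}
\begin{proof}
Let $\Lambda=d^{-1}f_*$ be the adjoint of composition with $f$ on $L^2(\mu_f)$. Comparing Laplacians and means gives $\Lambda G(\cdot,y)=d^{-1}G(\cdot,f(y))$. Suppose that $\chi$ is smooth or equal to $\phi$. Then $\chi_0=\chi-\int\chi\,d\mu_f$ equals $-\int G(\cdot,y)\,dd^c\chi(y)$. Hence
\begin{equation}\label{decay}
\|\Lambda^j\chi_0\|_{L^2(\mu_f)}\leq Cd^{-j}\|dd^c\chi\|,
\end{equation}
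where the last norm is the total variation. Put $w=\sum_{j\geq1}\Lambda^j\phi_0$. Then $\Lambda(\phi_0+w-w\circ f)=0$, and therefore
$$\sum_{j\in\mathbb Z}\int\phi_0\cdot(\phi_0\circ f^{|j|})\,d\mu_f=\|\phi_0+w-w\circ f\|^2_{L^2(\mu_f)}.$$
This number is positive by Theorem~\ref{zdunik}.

As $t\to0^+$, the smooth functions $\chi=\frac12\log(\|f'\|^2+t)$ converge to $\phi$ in $L^2(\mu_f)$, and $\|dd^c\chi\|$ stays bounded. By \eqref{decay}, the choice $\psi=\chi_0$ gives $\sum c_j>0$ for small $t$. Now fix this $\chi$ and let the map vary. Each $c_j$ varies continuously, by the weak continuity of $\mu_f$ and \eqref{mutail}. The series converges uniformly by \eqref{decay}. So the sum is bounded below by a positive number near $f$. We conclude by compactness, after rescaling.
\end{proof}

\subsection{Curves of large weight}
We keep the hypotheses of Theorem~\ref{rel}. Fix $0<\delta<\min(1/100,\theta-\theta')$, and put
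$$\eta=d^{-\delta n},\qquad k_1=\lfloor\delta n/10\rfloor,\qquad\Omega=E\times\{0,\dots,n-1\}.$$
The \emph{weight} of a subset of $\Omega$ is its cardinality divided by $\#E$, so $\Omega$ has weight $n$. Given an ordered pair $i\neq i'$, we attach to $(x,j)\in\Omega$ the point $(x_i,f_{i'}^j(x_{i'}))$. The weight of a curve is the weight of the set of elements whose point lies on it.

\begin{Prop}\label{heavy}
There exists $k_0$, depending only on $d,r,B,\theta,\delta$, with the following property. If $n$ is large in terms of the same numbers, then for some pair $i\neq i'$ there is an irreducible curve of degree at most $d^{k_0}$ and weight at least $\eta$.
\end{Prop}

Until the end of \S~\ref{S4.4}, we assume that there is no such curve, and seek a contradiction. Constants $C$ may now depend on $d,r,B,\theta,\delta$, but not on $k_0$, $n$ or the maps. We write $o(1)$ for a quantity tending to $0$ as $n\to\infty$, uniformly in the maps and in $E$. We take $n$ so large that $k_1>k_0$.

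Once $k_0$, $n$, $\#E$, the $e_i$ and the orders of the roots of unity are fixed, the counterexamples form a constructible set defined over $\Q$. So we may assume that all the data are defined over $\Qb$. We may also conjugate each $f_i$ separately. By Theorem~\ref{ingram}, followed by a conjugacy of bounded height, we can arrange that $\infty$ is not critical and that
\begin{equation}\label{Hcrit}
H\leq C\Big(1+\sum_i\sum_c\hh_{f_i}(c)\Big).
\end{equation}

\begin{Lem}\label{strata}
For each pair $i\neq i'$ there is a partition of $\Omega$ into sets $\Omega_k$, $k_0\leq k\leq k_1$, such that:
\begin{enumerate}[(1)]
\item $\Omega_k$ has weight at most $Ck$;
\item the elements of $\Omega_k$ lying on any given curve of degree at most $d^k$, irreducible or not, have weight at most $2d^k\eta$.
\end{enumerate}
\end{Lem}
\begin{proof}
Call an irreducible curve \emph{heavy} if it has degree at most $d^{k_1}$ and weight at least $\eta$. Put an element in $\Omega_k$ if $k\leq k_1$ is maximal such that it lies on no heavy curve of degree at most $d^k$. By our assumption, $k\geq k_0$. Property (2) holds because a curve of degree at most $d^k$ has at most $2d^k$ components. Property (1) is clear for $k=k_1$. Let $k<k_1$.

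A point, a horizontal line and a vertical line each have weight at most $n/\#E\leq nd^{-n/2}$. So heavy curves are transverse. There are fewer than $m=\lceil2n/\eta\rceil$ of them. Otherwise, by B\'ezout's theorem, the union of $m$ of them would have weight at least $m\eta-m^2d^{2k_1}nd^{-n/2}>n$.

Write $g=f_{i'}$. Consider all heavy curves $Y,Y'$ and all $0\leq s\leq\delta n$ such that $(\mathrm{id},g^s)(Y)\neq Y'$. Discard every $x\in E$ for which $x_i$ is the first coordinate of a point in one of the intersections $(\mathrm{id},g^s)(Y)\cap Y'$. By B\'ezout's theorem, at most $d^{4\delta n}$ elements are discarded. The corresponding part of $\Omega$ has weight at most $1$.

Let $x$ be a remaining element. Suppose that $(x,j)$ and $(x,j+s)$ belong to $\Omega_k$, where $0\leq s\leq\delta n$. They lie on heavy curves $Y$ and $Y'$ of degree at most $d^{k+1}$, and necessarily $Y'=(\mathrm{id},g^s)(Y)$. The ratio $\deg\pr_2/\deg\pr_1$ for $Y'$ is then $d^s$ times the ratio for $Y$. Hence $s\leq2k+2$. So $(x,j)\in\Omega_k$ for at most $(2k+3)(1+1/\delta)$ values of $j$, which proves (1).
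\end{proof}

\subsection{The heights are bounded}

\begin{Lem}\label{bounded}
If $k_0$ and $n$ are large enough, then $H\leq C$.
\end{Lem}
\begin{proof}
Fix $i$ and a critical point $c$ of $f_i$ that is not preperiodic. Let $x\in E$ and let $v$ be any place. By \eqref{deriv},
\begin{gather*}
-\log[x_i,c]\leq n\ell_v+\big|\log|\la_i(x)|\big|,\\
\big|\log|\la_{i'}(x)|\big|\leq Cn^2\ell_v+\sum_{j=0}^{n-1}\sum_{c'}p_n\big(f_{i'}^j(x_{i'}),c'\big),
\end{gather*}
where $c'$ runs over the critical points of $f_{i'}$. By \eqref{relation},
$$\big|\log|\la_i(x)|\big|\leq Bn\ell_v+B\sum_{i'\neq i}\big|\log|\la_{i'}(x)|\big|.$$
Let $\kappa$ be a large constant multiple of $n^2$. These inequalities and $p_\kappa\leq p_n$ give
$$p_\kappa(x_i,c)\leq B\sum_{i'\neq i}\sum_{c'}\sum_{j=0}^{n-1}\min\Big(p_n(x_i,c),\,p_n\big(f_{i'}^j(x_{i'}),c'\big)\Big).$$

Sum over $v$ and average over $E$. By Lemma~\ref{energy} (3), the left-hand side becomes at least $\hh_{f_i}(c)-o(1)H$. On the right, fix $i',c'$ and use the partition of Lemma~\ref{strata}. On $\Omega_k$ we apply Lemma~\ref{gcd}, noting that $p_n\leq p_{k+1}$. For the elements lying on the curve excluded there, we use \eqref{liouville}. We obtain
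$$\hh_{f_i}(c)\leq o(1)H+CH\sum_{k=k_0}^{k_1}\big(k^2d^{-k/2}+d^k\eta\big)\leq\big(Ck_0^2d^{-k_0/2}+o(1)\big)H.$$
The lemma now follows from \eqref{Hcrit}.
\end{proof}

\subsection{Proof of Proposition~\ref{heavy}}\label{S4.4}
Fix finitely many homogeneous integer polynomials defining the exceptional locus. One of them, say $\Phi$, does not vanish at $F_1$. By the product formula and Lemma~\ref{bounded},
$$\sum_v\big(\ell_v+\log^+|\Phi(F_1)|_v^{-1}\big)\leq C.$$
Hence there is a set $V$ of archimedean places, of total weight at least $1/2$, at which $\ell_v\leq C$ and $|\Phi(F_1)|_v\geq1/C$. At these places, all the $f_i$ lie in a fixed compact subset of $\Rat_d(\C)$, and $f_1$ lies in a fixed compact set of non-exceptional maps. Let $\sigma$ and $\psi_v$, for $v\in V$, be given by Lemma~\ref{variance} for $f_1$.

\subsubsection*{Truncation}
Let $y_1,\dots,y_m$ be a list of fixed points of $f_i^n$ with $\alpha\leq d^{-n/3}$. Then $\sum_v\Delta_v=0$ and $\alpha\geq1/(d^n+1)$. Lemma~\ref{energy} with $k=n$ gives, for any Lipschitz functions $\chi_v$,
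\begin{multline}\label{equi}
\sum_{v\in V}\Big|\frac1m\sum_s\chi_v(y_s)-\int\chi_v\,d\mu_{f_i,v}\Big|\\
\leq C\max_{v\in V}\Big((n\alpha)^{1/2}\|\nabla\chi_v\|_2+e^{-3n\ell_v}\Lip(\chi_v)\Big).
\end{multline}
For $v\in V$, put $\phi_i^t=\max(\log\|f_i'\|_v,-t)$. This function and its Lipschitz constant are bounded by $Ce^t$. Fix an integer $L$ with $n\max_V\ell_v\leq L\leq Cn$. We claim that for all integers $0\leq t\leq L$,
\begin{equation}\label{tail}
\sum_{v\in V}\frac1m\sum_s(\phi_i^t-\phi_i^L)(y_s)\leq Ce^{-t/C}.
\end{equation}
Indeed, the functions $\chi_l=\phi_i^{l-1}-\phi_i^l$ take values in $[0,1]$ and decrease with $l$. For $t<l\leq L$, bound $\chi_l$ by $\chi_{l'}$, where $l'=\min(l,\lceil n/20\rceil)\geq l/C$. By \eqref{mutail} and \eqref{equi}, its contribution is at most
$$Ce^{-l'/C}+Ce^{n/20}n^{1/2}d^{-n/6}\leq Ce^{-l/C}.$$
Summing over $l$ proves \eqref{tail}.

At a place $v\in V$, truncation at level $L$ has no effect on a non-attracting cycle of period dividing $n$. Each map has at most $2d-2$ attracting cycles. So for all but $Cn$ elements $x\in E$, the relation \eqref{relation} gives
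$$\sum_{i=1}^re_i\sum_{j=0}^{n-1}\phi_i^L(f_i^j(x_i))=-e_0n\log d.$$
For the other elements, both sides are $O(n^2)$. Multiply by $\psi_v(x_1)$, average over $E$, and sum over $V$. The right-hand side becomes $o(1)$ by \eqref{equi}, because $\psi_v$ has mean zero. Thus
\begin{equation}\label{sum}
\sum_{i=1}^re_i\Sigma_i=o(1),\qquad\text{where }\Sigma_i=\sum_{v\in V}\frac1{\#E}\sum_{(x,j)\in\Omega}\psi_v(x_1)\,\phi_i^L(f_i^j(x_i)).
\end{equation}

\subsubsection*{The term $\Sigma_1$}
Let $t=\lceil\sqrt n\,\rceil$. By \eqref{tail}, replacing $\phi_1^L$ by $\phi_1^t$ changes $\Sigma_1$ by $o(1)$. For $j\leq n/2$, apply \eqref{equi} to the function $\psi_v\cdot(\phi_1^t\circ f_1^j)$ and the points $x_1$. For $j>n/2$, apply it to $(\psi_v\circ f_1^{n-j})\cdot\phi_1^t$ and the points $f_1^j(x_1)$.

Composition with $f_1$ multiplies the Dirichlet norm by $\sqrt d$. So these functions have Dirichlet norm at most $Ce^td^{n/4}$. Their Lipschitz constants are at most $Ce^{t+n\ell_v}$. Since $\alpha\leq d^{-\theta n}$ and $\theta>1/2$, the errors are exponentially small. By \eqref{mutail}, removing the truncation from the resulting $n$ integrals costs $o(1)$. These integrals then become the numbers $c_j$, $-n/2<j\leq n/2$, of Lemma~\ref{variance}. Therefore
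\begin{equation}\label{diag}
\Sigma_1\geq\sigma/2-o(1).
\end{equation}

\subsubsection*{The terms $\Sigma_i$ for $i\geq2$}
Use Lemma~\ref{strata} for the pair $(1,i)$. The sets $\Omega_k$ of weight less than $\eta^{1/2}$ contribute $O(n^2\eta^{1/2})=o(1)$ in total. Fix one of the other sets, and put $D=d^k$ and $t=\lfloor k/10\rfloor$. Each point occurs at most $n$ times in the list of the $f_i^j(x_i)$ with $(x,j)\in\Omega_k$. So this list has $\alpha\leq d^{-n/3}$. By \eqref{tail}, replacing $\phi_i^L$ by $\phi_i^t$ changes the contribution of $\Omega_k$ by at most $Cke^{-k/C}$.

Draw $D^2$ elements of $\Omega_k$ independently and uniformly, and form the determinant $\sD$ of Lemma~\ref{indep} from the attached points. At each draw, some non-zero form of bidegree $(D-1,D-1)$ vanishes at all the previous points. The new row is independent of the previous rows unless this form also vanishes at the new point. By Lemma~\ref{strata} (2), that has probability at most $2D\eta^{1/2}$. Hence $\sD=0$ with probability at most $2D^3\eta^{1/2}\leq2D^{-2}$.

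Suppose that $\sD\neq0$. The points are periodic, so $\sum_v\log\|\sD\|_v=0$. By Lemma~\ref{basis}, $\log\|\sD\|_v\leq CD^2k\ell_v$ at every place. Thus the numbers
$$\tau_v=\max\Big(1,-\frac{\log\|\sD\|_v}{D^2k}\Big)$$
satisfy $\sum_{v\in V}\tau_v\leq C$. By Lemma~\ref{indep}, the average of $\sum_{v\in V}\psi_v(x_1)\phi_i^t(f_i^j(x_i))$ over the sample has absolute value at most $Ce^tkd^{-k/2}$.

The expectation of this sample average is the average over $\Omega_k$. The latter is therefore at most $Ce^t(kd^{-k/2}+d^{-2k})\leq Ce^{-k/C}$ in absolute value. By Lemma~\ref{strata} (1),
$$|\Sigma_i|\leq C\sum_{k\geq k_0}ke^{-k/C}+o(1).$$
For large $k_0$ and then large $n$, this contradicts \eqref{sum} and \eqref{diag}, since $e_1\neq0$. Proposition~\ref{heavy} is proved.\qed

\subsection{Proofs of Theorems~\ref{rel} and~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{rel}]
Let $D_0=d^{k_0}$, and let $Y$ be the curve given by Proposition~\ref{heavy}. For some $j$, it contains $(x_i,f_{i'}^j(x_{i'}))$ for at least $d^{(\theta-\delta)n}/n$ elements $x\in E$. These points are periodic, and each of their two coordinates determines $x$. So for large $n$ the curve $Y$ is transverse, and it is preperiodic by Theorem~\ref{unif} (1). Since $\theta-\delta>\theta'$, Lemma~\ref{branch} gives the conclusion.
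\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every attracting cycle and every cycle of parabolic petals attracts a critical point. Hence only $O(n)$ fixed points of $f^n$ or $g^n$, counted with multiplicity, have multiplier $0$ or $1$. We discard them. Fix $\theta>\theta_1>\dots>\theta_4>1/2$. For large $n$ there remain at least $d^{\theta_1n}$ pairs $(x,y)\in\Fix^*(f^n)\times\Fix^*(g^n)$, with distinct first and distinct second coordinates, whose multipliers $\la,\la'$ are equal in case (1) and have equal absolute values in case (2). Each application of Theorem~\ref{rel} below passes from one $\theta_l$ to the next.

Suppose that $g$ is exceptional. After discarding at most four more pairs, we have $d^{e_0n}\la\overline\la=1$ with $e_0\in\{-1,-2\}$. The number $\overline\la$ is the multiplier of $\overline f{}^{\,n}$ at $\overline x$. Theorem~\ref{rel} for $(f,\overline f)$ gives many $x$ for which $\la/\overline\la$ is a root of unity. For these, $d^{e_0n}\la^2$ is a root of unity. This contradicts the case $r=1$. So $g$ is non-exceptional.

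Part (1) is now Theorem~\ref{rel} for $(f,g)$ and the relation $\la/\la'=1$.

For (2), apply it to $(f,\overline f,g,\overline g)$, the tuples $(x,\overline x,y,\overline y)$, and the relation $\la\overline\la/(\la'\overline{\la'})=1$. If the resulting curve relates one of $f,\overline f$ to one of $g,\overline g$, we are done, after taking its complex conjugate if necessary. If it relates $f$ to $\overline f$, then on a large subset we may delete the coordinate $\overline x$ and replace $\la\overline\la$ by $\la^2$. The pair $g,\overline g$ is treated in the same way. We then apply the theorem again. After at most two deletions, only the first alternative is possible.
\end{proof}

\section{Stably isospectral maps}\label{S5}
We prove Theorem~\ref{stable}. The idea is to write the spectrum as an average over a finite group and to compare the distributions of the terms, as in Sunada's construction \cite{Sun}.

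Let $f,g$ be stably isospectral. If one of them is exceptional, then both are, by Theorem~\ref{main}. Exceptional maps have finitely many spectra, so a single $M$ works for all such pairs. Assume from now on that $f$ and $g$ are non-exceptional.

Let $(A,\pi,\Gamma)$ and $(A',\pi',\Gamma')$ be given by Lemma~\ref{lift} for $f$ and $g$. There is $q_0=q_0(d)$ such that $A^{q_0}$ commutes with $\Gamma$ and $A'^{q_0}$ commutes with $\Gamma'$. Then $A^{q_0}$ maps the two-point fixed set of each $\gamma\in\Gamma\setminus\{1\}$ into itself, and similarly for $A'$. Replace $f,g,A,A'$ by their $2q_0$-th iterates, and $d$ by $d^{2q_0}$. Now $A$ commutes with $\Gamma$ and fixes every periodic point with non-trivial stabilizer. The same holds for $A'$.

Let $D_0$ be given by Theorem~\ref{rel} for $r=2$, $B=1$, $\theta=2/3$ and $\theta'=3/5$. Preimages under $(\pi,\pi')$ of curves of degree at most $D_0$ have degree bounded in terms of $d$. By Theorem~\ref{unif} (2), there is $q=q(d)$ such that every $(A,A')$-periodic transverse component of such a preimage is invariant under $(A,A')^q$. We show that $S_n(f)=S_n(g)$ for every multiple $n$ of $q$. This gives the theorem with $M=2q_0q$. Below, $n$ is always a multiple of $q$.

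Define the \emph{type} of $\gamma\in\Gamma$ to be the isomorphism class of the following data:
\begin{itemize}
\item the set $\Per(A)$ of periodic points, with the commuting permutations $\gamma$ and $A^q$;
\item for every $n$, the multipliers of $A^n$ and of $\gamma A^n$ at each of their fixed points.
\end{itemize}
All these fixed points belong to $\Per(A)$. Since $\Per(A)$ is infinite, the type determines the order of $\gamma$. Types of elements of $\Gamma'$ are defined using $A'$.

We work in the $\Q$-vector space with basis $[t]$, $t\in\C$. The \emph{mass} of an element is the sum of the absolute values of its coefficients. Summing over distinct points, put
$$T_n(f)=\sum_{f^n(z)=z}[(f^n)'(z)],\qquad b_n(\gamma)=\sum_{\gamma A^n(x)=x}[(\gamma A^n)'(x)].$$
Multiple fixed points have multiplier $1$, so $T_n(f)$ determines $S_n(f)$. By the bound on parabolic points used above, $T_n(f)$ and $S_n(f)$ differ by mass $O(n)$. Similarly, $b_n(\gamma)$ has mass $d^n-O(n)$, since $(\gamma A^n)^{\#\Gamma}$ is an iterate of $A$.

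\begin{Lem}\label{average}
There are elements $\varepsilon_n(\gamma)$ of bounded mass, depending only on $n$ and the type of $\gamma$, such that
$$T_n(f)=\frac1{\#\Gamma}\sum_{\gamma\in\Gamma}\big(b_n(\gamma)+\varepsilon_n(\gamma)\big).$$
The same formula holds for $g$ and $\Gamma'$.
\end{Lem}
\begin{proof}
Let $z$ be fixed by $f^n$, and let $\nu$ be the order of the stabilizers in $\pi^{-1}(z)$. There are exactly $\#\Gamma$ pairs $(x,\gamma)$ with $\pi(x)=z$ and $\gamma A^n(x)=x$. For each of them, $(f^n)'(z)=(\gamma A^n)'(x)^\nu$. If $\nu>1$, then $x$ is fixed by $A$, and $\gamma$ runs over its stabilizer. Hence $\#\Gamma\cdot T_n(f)-\sum_\gamma b_n(\gamma)$ is the sum, over the periodic points $x$ with $\nu>1$, of $c_\nu((A^n)'(x))$, where
$$c_\nu(t)=\nu[t^\nu]-\sum_{\zeta^\nu=1}[\zeta t].$$
Define $c_e^*$ recursively by $\sum_{e\mid\nu}\varphi(e)c_e^*=c_\nu$, where $\varphi$ is Euler's function. Then $c_1^*=0$. A stabilizer of order $\nu$ is cyclic, so it has $\varphi(e)$ elements of each order $e\mid\nu$. We may therefore take $\varepsilon_n(1)=0$ and, for $\gamma\neq1$,
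\[
\varepsilon_n(\gamma)=\sum_{x\in\Per(A),\ \gamma(x)=x}c^*_{\ord(\gamma)}\big((A^n)'(x)\big).\qedhere
\]
\end{proof}

\begin{Lem}\label{type}
Let $\gamma\in\Gamma$ and $\gamma'\in\Gamma'$. If $n$ is large and $b_n(\gamma)$, $b_n(\gamma')$ have at least $d^{3n/4}$ common terms, then $\gamma$ and $\gamma'$ have the same type.
\end{Lem}
\begin{proof}
Match fixed points $x$ of $\gamma A^n$ with fixed points $y$ of $\gamma'A'^n$ having the same multiplier. Discard the pairs with multiplier zero or with a non-trivial stabilizer. We can keep at least $d^{2n/3}$ of the others so that the points $\pi(x)$ are distinct and the points $\pi'(y)$ are distinct. Apply Theorem~\ref{rel} to these images.

After exchanging $f$ and $g$ if necessary, we get an integer $j$ and a periodic curve of degree at most $D_0$ whose preimage has a component $Y$ containing at least $d^{n/2}$ of the points $(x,A'^j(y))$. The curve $Y$ is transverse and $(A,A')$-preperiodic. By Lemma~\ref{branch} it is periodic, so it is invariant under $(A,A')^q$. The points $(x,A'^j(y))$ are fixed by $(\gamma A^n,\gamma'A'^n)$. They therefore also lie on $(\gamma,\gamma')(Y)$. By B\'ezout's theorem, $(\gamma,\gamma')(Y)=Y$.

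Let $R$ and $\tilde\gamma$ be the commuting maps induced by $(A,A')^q$ and $(\gamma,\gamma')$ on the normalization of $Y$. The map $\pr_1:\Per(R)\to\Per(A)$ is surjective because $\pr_1$ has finite fibers. It is injective because $w_1\circ\pr_1=R^s$, by Theorem~\ref{pak} (2). Comparing local degrees shows that a periodic point of $R$ is superattracting exactly when its image is. At the other periodic points, the identity $w_1\circ\pr_1=R^s$ shows that $\pr_1$ is unramified. So $\pr_1$ identifies the data of $(R,\tilde\gamma)$, including the multipliers, with those of $(A^q,\gamma)$. In the same way, $\pr_2$ identifies them with those of $(A'^q,\gamma')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
For a type $\kappa$, let $m(\kappa)$ be its proportion in $\Gamma$ minus its proportion in $\Gamma'$. These numbers have sum zero. By hypothesis, $S_n(f)=S_n(g)$ for arbitrarily large multiples $n$ of $q$. For such $n$, Lemma~\ref{average} shows that $\sum_\kappa m(\kappa)b_n(\kappa)$ has mass $O(n)$.

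Suppose that some $m(\kappa)$ is positive. Since $b_n(\kappa)$ has mass $d^n-O(n)$, it has at least $d^n/C$ terms in common with some $b_n(\kappa')$ for which $m(\kappa')<0$. The type $\kappa$ occurs in $\Gamma$, and $\kappa'$ occurs in $\Gamma'$. Lemma~\ref{type} gives $\kappa=\kappa'$, a contradiction.

Thus every $m(\kappa)$ vanishes. By Lemma~\ref{average}, $T_n(f)=T_n(g)$ for every multiple $n$ of $q$, and hence $S_n(f)=S_n(g)$. Finally, the equations $S_{kM}(f)=S_{kM}(g)$, $k\geq1$, define a Zariski closed subset of $\sM_d\times\sM_d$.
\end{proof}

\section{Further directions and problems}\label{S6}
Our bound $N$ depends on $d$ through Theorems~\ref{unif} and~\ref{ingram} and through the compactness argument in Lemma~\ref{variance}.

\begin{Que}
Is there a period $n$, independent of the degree, such that $S_n(f)=S_n(g)$ forces any two non-exceptional rational maps $f,g$ to be intertwined?
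\end{Que}

The full strength of the condition $\theta>1/2$ is needed only for \eqref{diag}. We know no reason for the number of coincidences to grow with the period at all.

\begin{Que}
Is the number of distinct values common to $S_n(f)$ and $S_n(g)$, among the cycles of exact period $n$, bounded in terms of $d$ when $f$ and $g$ are non-exceptional and not intertwined?
\end{Que}

\end{document}
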